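# Donaldson invariants of small energy are topological invariants

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

This paper identifies a range in which Donaldson theory depends only on the underlying topological 4-manifold.

For manifolds with $b_+=1$, the wall crossing formula of Li–Liu [LL] and Okonek–Teleman [OT] expresses the difference of the two Seiberg–Witten invariants through the cohomology ring. In [OT] it is deduced that the invariants themselves are topological when there is a metric of positive scalar curvature. For $b_1=0$ the curvature hypothesis cannot be dropped, as the Dolgachev surfaces show. The manifolds with $b_+=1$ and $b_1\ge2$, on the other hand, lie in the range
$$e+\sigma=2(1-b_1+b_+)\le 0 .$$
This range also contains $T^4$ and all products $S^1\times Y$. Some rigidity is known there. The Seiberg–Witten invariant of the *standard* smooth structure on $S^1\times Y$ is a torsion invariant [MT]. For homology tori and for spin structures, certain invariants are topological modulo 2 [RS], [RSa], [B]. For general manifolds, Donaldson and Sullivan [DS] proved that Donaldson's invariants are preserved by *quasiconformal* homeomorphisms.

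We prove a rigidity theorem for arbitrary homeomorphisms, with rational coefficients and with no condition on curvature or fundamental group. It concerns the $PU(N)$-Donaldson invariants $D_X(E)$ of Kronheimer [K]. Here $E$ is a bundle of rank $N$ with $c_1(E)$ prime to $N$. If $\kappa(E)$ denotes its instanton number, then $D_X(E)$ has degree
$$d(E)=4N\kappa(E)-\tfrac12(N^2-1)(e+\sigma).$$
Our main result, Theorem 9, is the following.

*Let $f:X\to X'$ be an orientation-preserving homeomorphism of closed connected smooth 4-manifolds with $b_+\ge1$. There is a number $\kappa_0>0$, independent of the rank, such that*
$$D_X(f^*E')=\pm D_{X'}(E')\circ f_*\qquad\text{whenever }\ \kappa(E')<\kappa_0 .$$
*For $b_+=1$ the two sides are computed at any fixed pair of corresponding generic period points.*

The uniformity in $N$ is the essential point. When $e+\sigma=0$ it shows that **the Donaldson invariants of any given degree are homeomorphism invariants in all sufficiently large ranks**. In degree zero this holds in every rank. Both statements fail for the K3 surface [K].

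In the last section we apply the method to Floer's instanton homology. Homeomorphic cobordisms with $e+\sigma=0$ induce maps which, up to sign, differ by a nilpotent operator. In particular, every smooth structure on $[0,1]\times Y$ induces an isomorphism.

Our motivation is the expectation that the Seiberg–Witten invariants of index 0 are topological when $e+\sigma=0$. We do not prove this. The conjecture of Mariño and Moore [MM] links it to our theorem, as explained in Section 5.

The proof compares $X$ and $X'$ on a common stabilization $X\#k(S^2\times S^2)$. There the usual invariants vanish, so we drop the $k(N^2-1)$ equations which cause the vanishing in Donaldson's connected sum theorem [DK]. The resulting equations can be deformed from one description of the manifold to the other, as long as the energy is small. Two earlier ideas guided this argument. One is the homotopy invariance of signatures twisted by almost flat bundles [HS]. The other is the freedom to choose a positive subbundle in the virtual classes of Borisov and Joyce [BJ].

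## 2 The relaxed anti-self-duality equations

Let $M$ be a compact connected oriented Riemannian 4-manifold, possibly with boundary, and let $\pi:\tilde M\to M$ be its universal covering. Let $E$ be a Hermitian bundle of rank $N\geq2$ on $M$, and put $w:=c_1(E)$. By a connection we mean a connection $A$ in the associated $PU(N)$-bundle. Its curvature $F=F_A$ takes values in $su(E)$. Spaces of connections are completed in a high Sobolev norm.

We write $|\cdot|$ for the Hilbert–Schmidt norm and $\|\cdot\|$ for the $L^2$-norm, and we put
$$\varepsilon:=\|F_A\|_{L^2(M)} .$$
The letters $c,C,\delta$ denote positive constants which may change from line to line, but **never depend on $N$, $E$ or $A$**. Three facts make this possible:

- the inequality $|ab|\le|a|\,|b|_{\rm op}$;
- Kato's inequality;
- the Poincaré inequalities in $L^1$ and $L^2$, whose constants for vector-valued functions do not depend on the dimension of the target.

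An $A$-parallel orthogonal projection $p$ of $E$ defines the class
$$\xi(p):=\big[\tfrac{i}{2\pi}{\rm tr}(pF_A)\big]=c_1({\rm im}\,p)-\tfrac{{\rm rk}\,p}{N}\,w\ \in H^2(M,\mathbb Q).$$

**Lemma 1.** *If $\varepsilon<\delta$, then $\langle w,S\rangle\equiv0 \pmod N$ and $\langle\xi(p),S\rangle=0$ for every spherical class $S$ and every parallel projection $p$.*

**Proof:** It suffices to treat finitely many smooth spheres which generate the Hurewicz image. Place each of them in a family $S^2\times D^m\to M$ which is a submersion in the $D^m$-direction. Averaging over $D^m$, we find a member $S$ with $\int_S|F|\le C\varepsilon<\pi$.

Sweep out $S$ by based loops. Their holonomies lift to a path in $SU(N)$ from $1$ to the central element $\exp(\pm2\pi i\langle w,S\rangle/N)$. This path has length $<\pi$, so no eigenvalue reaches $-1$. The principal logarithm is therefore continuous and trace-free along the path, and the end point must be $1$. For the same reason the determinant of the holonomy on ${\rm im}\,p$ has winding number zero. This number is $\pm\langle\xi(p),S\rangle$. ∎

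It follows that $\pi^*A$ lifts to a connection $\nabla$ in an $SU(N)$-bundle $\tilde E$ on $\tilde M$. Fix a compact connected domain $\Omega$ with smooth boundary in the interior of $\tilde M$.

**Lemma 2.** *If $\varepsilon<\delta$, there is a bundle map $u:\Omega\times\mathbb C^N\to\tilde E|_\Omega$ with*
$$|u|_{\rm op}\le1,\qquad \|\nabla u\|+\|u^*u-1\|\le C\varepsilon .$$

**Proof:** On a coordinate ball $B$, let $u_y$ be the frame obtained by parallel transport along the rays from $y\in B$. Then
$$|\nabla u_y|(x)\le C\int_0^1|F|\big(y+t(x-y)\big)\,dt .$$
Square this and integrate over $B\times B$, first in $x$ when $t\ge\frac12$ and first in $y$ when $t\le\frac12$. We find a point $y$ with $\|\nabla u_y\|\le C\varepsilon$.

Choose a locally finite cover of the interior of $\tilde M$ by small geodesically convex balls $B_i$. Its nerve is simply connected. Let $K_0$ be the finite connected subcomplex spanned by the balls which meet $\Omega$. Let $K_1\supset K_0$ be a finite subcomplex in which all loops of $K_0$ contract.

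On the balls of $K_1$ take special unitary frames $u_i$ as above. By Poincaré's inequality, $u_i^*u_j$ is $C\varepsilon$-close in $L^2(B_i\cap B_j)$ to a constant $g_{ij}\in SU(N)$. Hence $|g_{ij}g_{jl}g_{li}-1|\le C\varepsilon$ for every triangle of $K_1$. The norm is bi-invariant, so the product of the $g_{ij}$ around each of finitely many generating loops of $K_0$ is also $C\varepsilon$-close to $1$.

Multiply the $u_i$ by constants so that $g_{ij}=1$ along a maximal tree of $K_0$. Then $\|u_i-u_j\|\le C\varepsilon$ on all overlaps in $K_0$. We put $u:=\sum\chi_iu_i$ for a partition of unity $(\chi_i)$. ∎

For $v\in su(N)$, let $\hat v$ be the trace-free part of $uvu^*$. Consider the Laplacian $\nabla^*\nabla$ on sections of $su(\tilde E)|_\Omega$, with Neumann boundary conditions.

**Lemma 3.** *There is a constant $\lambda_0>0$, smaller than the first positive Neumann eigenvalue of $\Omega$, with the following properties. If $\varepsilon<\delta$, the span $V_A(\Omega)$ of the eigensections with eigenvalue $\le\lambda_0$ has dimension $N^2-1$. Every $s\in V_A(\Omega)$ is the projection of a unique $\hat v$, and*
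$$c|v|\le\|s\|\le C|v|,\qquad \|\nabla s\|+\|s-\hat v\|\le C\varepsilon\|s\| .$$
*The spaces $V_A(\Omega)$ form a smooth, oriented, gauge-equivariant vector bundle.*

**Proof:** We have $\|\nabla\hat v\|\le C\varepsilon|v|$ and $\|\hat v\|={\rm Vol}(\Omega)^{1/2}|v|(1+O(\varepsilon))$. So there are at least $N^2-1$ eigenvalues $\le C\varepsilon^2$.

Suppose that $s$ is orthogonal to all $\hat v$, with $\|s\|=1$ and $\|\nabla s\|^2\le\lambda_0$. The inequalities of Kato and Sobolev bound $\|s\|_{L^4}$, so $\|s\|_{L^1}\ge c$. The matrix function $m:=u^*su$ satisfies
$$\|dm\|_{L^1}\le C(\sqrt{\lambda_0}+\varepsilon),\qquad \|{\rm tr}\,m\|_{L^1}+\|s-umu^*\|_{L^1}\le C\varepsilon .$$
The mean value of $m$ is a scalar matrix, and so has norm $\le C\varepsilon$. Poincaré's inequality now gives $\|s\|_{L^1}\le C(\sqrt{\lambda_0}+\varepsilon)$. This is absurd when $\lambda_0$ and $\delta$ are small.

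Thus there are exactly $N^2-1$ eigenvalues $\le\lambda_0$. The component of $\hat v$ orthogonal to $V_A(\Omega)$ has norm at most $\lambda_0^{-1/2}\|\nabla\hat v\|$, which gives the estimates. Smoothness in $A$ follows from the spectral gap.

For two choices $u,u'$, the function $u^*u'$ is $L^2$-close to a constant unitary matrix $U$. The corresponding isomorphisms $su(N)\to V_A(\Omega)$ differ by an operator close to ${\rm Ad}\,U$. They therefore define the same orientation. ∎

**Definition 4.** Fix $\gamma\in\pi_1(M)$. A *positive system* is a tuple $h=(h_1,\dots,h_k)$ of closed 2-forms with compact support in the interior of $\tilde M$, such that
$$\sum_{g\in\pi_1(M)}\Big(\int_{\tilde M}h_i\wedge g^*h_j\Big)g=\delta_{ij}\,L_i(\gamma)\quad\text{in }\mathbb R[\pi_1(M)].$$
Here the $L_i$ are real Laurent polynomials which are positive on the unit circle.

The forms $\bar h_i:=\pi_*h_i$ span a positive definite space, and their classes are dual to real combinations of spheres. Given $h$, choose $\Omega$ large and put
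$$V_A:=V_A(\Omega)^{\oplus k},\qquad \beta(A,s):=\pi_*\sum_ih_i\otimes s_i\ \in A^2(M,su(E)).$$

**Proposition 5.** *If $\varepsilon<\delta$, then $\beta=\beta(A,s)$ satisfies:*

*i) $\|\beta\|\le C\|s\|$.*

*ii) $\int_M\langle\beta\wedge\beta\rangle\ge c\|s\|^2$.*

*iii) $\big|\int_M\langle F_A\wedge\beta\rangle\big|\le C\varepsilon^2\|s\|$.*

*iv) For every parallel projection $p$, the form $i\,{\rm tr}(p\beta)$ is a linear combination of the $\bar h_i$ with constant coefficients.*

*The domain and the constants can be chosen uniformly along a compact path of positive systems.*

**Proof:** *i)* is clear.

*ii)* The integral is the finite sum $\sum_{i,j,g}\int\langle s_i,g^*s_j\rangle\,h_i\wedge g^*h_j$. Let $\Omega_0$ be a connected domain containing the supports of the $h_i$. Let $\Omega_1$ be a connected domain which contains $g\Omega_0$ for the elements $g$ in this sum, and $\gamma^m\Omega_0$ for $|m|\le\max\deg L_i$. We require $\Omega\supset\Omega_1\cup\gamma\Omega_1$.

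On $\Omega_0$ the function $\langle s_i,g^*s_j\rangle$ has a differential of $L^1$-norm $\le C\varepsilon\|s\|^2$. We may replace it by its mean value, with an error of the same size. By Definition 4, only the mean values of $\langle s_i,(\gamma^m)^*s_i\rangle$ then remain.

Lift $\gamma$ to an automorphism of $(\tilde E,\nabla)$. On $\Omega_1$ we have $\|\gamma^*u-uU\|\le C\varepsilon$ for a constant unitary matrix $U$. With $v_i$ as in Lemma 3, we obtain
$$\int_M\langle\beta\wedge\beta\rangle=\sum_i\langle v_i,L_i({\rm Ad}\,U)v_i\rangle+O(\varepsilon)\|s\|^2 .$$
Since ${\rm Ad}\,U$ is orthogonal, the spectral theorem gives the claim.

*iii)* The integral equals $\sum_i\int_{\tilde M}\langle F,s_i\rangle\wedge h_i$. Replacing $s_i$ by $\hat v_i$ changes it by at most $C\varepsilon^2\|s\|$. Now $\langle F,\hat v_i\rangle=\langle u^*Fu,v_i\rangle$, and
$$u^*Fu=d(u^*\nabla u)-(\nabla u)^*\wedge\nabla u .$$
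The first term contributes nothing, by Stokes' theorem. The second has $L^1$-norm $\le C\varepsilon^2$.

*iv)* The map $s\mapsto{\rm tr}(ps)$ commutes with the Neumann Laplacians. By the choice of $\lambda_0$, it sends $V_A(\Omega)$ to the constants. ∎

**Definition 6.** A *relaxation* consists of the following data: an oriented, gauge-equivariant Euclidean bundle $V$ of rank $k(N^2-1)$ over $\{\varepsilon<\delta\}$; forms $\bar h_i$ as above; and an equivariant map $\beta$, linear in $s\in V_A$, which satisfies *i)–iv)*. The *relaxed anti-self-duality equation* for a pair $(A,s)$ is
$$F_A^+=\beta(A,s)^+ .\tag{$R$}$$

All our relaxations will be built from eigensections by restriction, spectral projection and push-forward. By interior regularity, $\beta$ is then a compact perturbation of the equation. It also respects every parallel orthogonal splitting of $su(E)$.

When the metric in $(R)$ varies, we keep the metric defining $V$ fixed. Conditions *i)–iv)* are not affected by a bounded change of metric.

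For closed $M$, the instanton number $\kappa(E):=\langle c_2(E)-\frac{N-1}{2N}w^2,[M]\rangle$ satisfies
$$8\pi^2\kappa(E)=\|F^-\|^2-\|F^+\|^2 .$$

**Proposition 7.** *Fix a relaxation, and let $\delta$ be sufficiently small.*

*i) If $\varepsilon<\delta$ and $\|F_A^+-\beta(A,s)^+\|\le\eta$, then*
$$\varepsilon^2+\|s\|^2\le C\big(\|F^-\|^2-\|F^+\|^2+C\eta^2\big).$$

*ii) For closed $M$ there is a constant $\kappa_0>0$ such that, if $\kappa(E)<\kappa_0$, all solutions of $(R)$ have $\varepsilon\le\delta/4$, and their moduli space is compact.*

*The constants depend only on those of Proposition 5.*

**Proof:** *i)* The first two conditions give $\|s\|\le C\|\beta^+\|$ and $\|\beta^-\|\le\vartheta\|\beta^+\|$, with a constant $\vartheta<1$. The third gives
$$(F^+,\beta^+)\le(F^-,\beta^-)+C\varepsilon^2\|\beta^+\| .$$
Hence
$$\|F^+\|\le\vartheta\|F^-\|+C\varepsilon^2+2\eta .\tag{1}$$
Since $\varepsilon^2\le\delta(\|F^+\|+\|F^-\|)$, the quadratic term can be absorbed by increasing $\vartheta<1$ slightly. The claim follows.

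*ii)* The bound is the case $\eta=0$ of *i)*. For compactness, fix $E$ and assume $\delta^2<8\pi^2$. Along a sequence of solutions, $s$ and hence $F^+$ are bounded in $L^4$. If the curvature concentrated at a point, rescaling would produce a non-trivial instanton on $\mathbb R^4$. Such an instanton has energy at least $8\pi^2$, so there is no concentration. Uhlenbeck's gauge fixing and elliptic regularity for $A$ and $s$ now yield a convergent subsequence, as in [DK], Section 4.4. ∎

## 3 Donaldson invariants of small energy

Let $X$ be a closed connected oriented smooth 4-manifold with $b_+\ge1$. We call $E$ *admissible* if $w$ takes a value prime to $N$ on some integral homology class. Then $\xi(p)\neq0$ for every parallel projection $p\ne0,1$.

Let $\mathcal B^*(E)$ be the space of irreducible connections modulo gauge transformations of determinant 1. The characteristic classes of the universal $PU(N)$-bundle give classes
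$$\mu_j(a)\in H^{2j-\dim a}(\mathcal B^*(E),\mathbb Q),\qquad 2\le j\le N,\quad a\in H_*(X,\mathbb Q).$$
The letter $z$ will denote a polynomial in these classes.

Suppose $\kappa(E)<1$. Then the moduli space of anti-self-dual connections is compact. If it contains no reducible points, it is the compact zero locus of an orientable Fredholm section of index $d(E)$. Such a zero locus has a fundamental class, which is invariant under homotopies with compact zero locus [Br]. Evaluating $z$ on this class gives the invariant $D_X(E)(z)$. It can be computed with any small regularizing perturbation, for instance those of [K]. We disregard the overall sign.

For $b_+>1$ the invariant does not depend on the generic metric. For $b_+=1$ we use a metric whose period point $\omega_0\in H^2(X,\mathbb R)$, $\omega_0^2=1$, is *generic*. This means that $\omega_0$ is orthogonal to no non-zero rational class. Every period point is realized by some metric [S].

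Now let $M:=X\#k(S^2\times S^2)$, and let $q:M\to X$ be the collapsing map. We pull back $E$ by $q$, and we regard $H_*(X)$ as a summand of $H_*(M)$. A metric $g$ on $X$ gives connected sum metrics $g_r$, $0<r\le r_0$, whose necks have size $r$.

In the $i$-th summand, fix the complement $\Omega_i$ of a ball containing the neck. Fix also a Thom form $h_i^0$ of the diagonal sphere, supported inside $\Omega_i$. Proposition 5, applied to a neighbourhood of each $\Omega_i$, gives the *standard relaxation*
$$V_A=\bigoplus_iV_A(\Omega_i),\qquad\beta^0(A,s)=\sum_ih_i^0\otimes s_i .$$
Its constants do not depend on $r$.

For any relaxation on $M$, the equation $(R)$ defines an orientable Fredholm section over the total space of $V$ on $\{\varepsilon<\delta\}\subset\mathcal B^*(q^*E)$. Its index is
$$d(q^*E)+k(N^2-1)=d(E).$$

**Proposition 8.** *Let $E$ be admissible with $\kappa(E)<\kappa_0$. Suppose that it has no reducible $g$-anti-self-dual connection. For all sufficiently small $r$, the standard relaxed equation on $(M,g_r)$ has no reducible solution, and $z$ takes the value $\pm D_X(E)(z)$ on its fundamental class.*

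Here $r$ is allowed to depend on $E$.

**Proof:** Make the compact moduli space on $X$ regular by a small holonomy perturbation supported away from the points where the sums are formed.

Consider solutions on $(M,g_r)$ with $r\to0$. As in Proposition 7, no energy can concentrate, either at a point or in a neck. So a subsequence converges to a solution on $X$ and to a solution of $(R)$ on each $S^2\times S^2$.

On such a summand $w=0$, and the instanton number is an integer of absolute value $<1$. By Proposition 7 *i)*, the limit there is the trivial connection with $s=0$. The limit on $X$ therefore belongs to $E$, and is irreducible.

At the trivial solution on $S^2\times S^2$, the linearized equation is
$$(a,v)\longmapsto d^+a-(h_i^0)^+\otimes v,\qquad d^*a=0,\quad v\in su(N).$$
This operator is bijective, because $b_1=0$ and the positive class $[h_i^0]$ pairs non-trivially with the self-dual harmonic form. Thus the solutions on both sides of each neck are unobstructed. The gluing parameter is absorbed by the stabilizer of the trivial connection.

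We can now apply the unobstructed case of the gluing theorem of [DK], Sections 7.2 and 7.3. The additional terms do not affect the neck estimates, since they are smooth functions of the data on fixed sets away from the necks, and are supported there.

We obtain a diffeomorphism of the two moduli spaces, under which the universal bundles correspond by $q$. By excision ([DK], Section 7.1) it respects the orientations up to an overall sign. ∎

## 4 The comparison theorem

**Theorem 9.** *Let $f:X\to X'$ be an orientation-preserving homeomorphism of closed connected oriented smooth 4-manifolds with $b_+\ge1$. If $b_+=1$, fix metrics $g,g'$ whose period points are generic and correspond under $f$. There is a number $\kappa_0>0$ with the following property. For every $N\geq2$ and every admissible bundle $E'$ of rank $N$ on $X'$ with $\kappa(E')<\kappa_0$,*
$$D_X(f^*E')(z)=\pm D_{X'}(E')(f_*z),$$
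*with a sign independent of $z$.*

We first join the two standard relaxations by a path. We then deal with the reducible solutions along this path.

### 4.1 Stable diffeomorphisms

Let $f$ be an orientation-preserving homeomorphism of compact connected oriented smooth 4-manifolds, which is a diffeomorphism near the boundary. Its Casson–Sullivan invariant
$$cs(f)\in H^3(X,\partial X;\mathbb Z_2)=H_1(X,\mathbb Z_2)$$
is additive under composition. We use two facts about it.

- If $cs(f)=0$, then after connected sum with enough copies of $S^2\times S^2$, the map $f\#{\rm id}$ is pseudo-isotopic relative to the boundary to a diffeomorphism ([FQ], Section 8.6; see also [G]).
- For every embedded circle $\gamma\subset X$ with tubular neighbourhood $\nu(\gamma)$, there is a self-homeomorphism of $X\#(S^2\times S^2)$ which is supported in $\nu(\gamma)\#(S^2\times S^2)$ and has invariant $[\gamma]$ (the stable realization theorem of [G] and its proof).

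**Lemma 10.** *For some $k$ there is a diffeomorphism*
$$\Phi:M=X\#k(S^2\times S^2)\to X'\#k(S^2\times S^2),$$
*equal to $f$ near the boundary, with $q'\Phi\simeq fq$. Moreover there is a compact path of relaxations on $M$ which joins the standard relaxation for $X$ to the pull-back of the standard relaxation for $X'$.*

**Proof:** Let $\gamma$ represent $cs(f)$. Let $\psi$ be the corresponding self-homeomorphism, formed with the first summand. For large $k$, the map $(f\#{\rm id})\circ\psi$ is homotopic to a diffeomorphism $\Phi$.

The maps $q\psi$ and $q$ differ only on $Z:=\nu(\gamma)\#(S^2\times S^2)$, which they both send to $\nu(\gamma)\simeq S^1$. They are homotopic because $H^1(Z,\partial Z)=0$. Hence $q'\Phi\simeq fq$.

Let $P_i,Q_i\in H_2(\tilde M)$ be lifts of the diagonal and the antidiagonal of the $i$-th summand. Suitable lifts of the standard forms for $X'$ pull back to a positive system dual to the classes $\psi_*^{-1}P_i$. These classes equal $P_i$ for $i>1$. Since $\psi$ preserves the equivariant intersection form of $Z$,
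$$\psi_*^{-1}P_1=a(\gamma)P_1+b(\gamma)Q_1 ,$$
where $a,b$ are real Laurent polynomials with $|a|^2-|b|^2=1$ on the unit circle.

We deform this system through positive systems in three steps.

1. Interpolate linearly to the corresponding combinations of translates of Thom forms. This does not change the classes in compactly supported cohomology.
2. Scale $b$ to zero.
3. Move the roots of $a$ radially to $0$ or $\infty$, away from the unit circle, and rescale. This deforms $a(\gamma)$ to $\pm\gamma^m$.

We arrive at a system consisting of lifts of the forms $\pm h_i^0$. With one large domain $\Omega$, Proposition 5 turns this path into a path of relaxations.

It remains to pass from $\Omega$ to the domains $\Omega_i$ at each end of the path. We may assume that $\Omega$ contains the relevant lifts of the $\Omega_i$. Let $\rho_i:V_A(\Omega)\to V_A(\Omega_i)$ be restriction followed by projection. By Lemma 3 this is an isomorphism, and
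$$\|s|_{\Omega_i}-\rho_is\|\le C\varepsilon\|s\| .$$
Absorb the signs of the $\pm h_i^0$ into $\rho=\oplus\rho_i$. The maps $(1-t)\beta(A,s)+t\beta^0(A,\rho s)$ then differ from $\beta(A,s)$ by at most $C\varepsilon\|s\|$ in $L^2$. They therefore satisfy *i)–iii)* for small $\delta$, and they clearly satisfy *iv)*. ∎

Put $E:=f^*E'$. We obtain a family of equations $(R_t)$ on $M$ in three parts.

1. Use the standard relaxation for $X$ and the metrics $g_r$, with $r$ increasing from $r_1$ to $r_0$.
2. Use the path of Lemma 10, together with a fixed path of metrics from $g_{r_0}$ to $\Phi^*g'_{r_0}$.
3. Use the standard relaxation for $X'$ and the metrics $\Phi^*g'_r$, with $r$ decreasing from $r_0$ to $r_1$.

The constants of Proposition 5 are uniform in $t$ and independent of $r_1$. Hence so is the number $\kappa_0$ of Proposition 7.

Given $E$ with $\kappa(E)<\kappa_0$, choose $r_1$ so small that Proposition 8 applies at both ends. The moduli space of the whole family is compact. Theorem 9 follows as soon as reducible solutions are excluded.

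### 4.2 The case $b_+>1$

Take $g,g'$ generic. Let $(A,s)$ be a solution with a parallel projection $p\ne0,1$. By *iv)*, the form $\frac{i}{2\pi}{\rm tr}\big(p(F_A-\beta)\big)$ is closed and anti-self-dual. Its class is $\xi(p)-\sum x_i[\bar h_i]$ for some $x\in\mathbb R^k$. This class is non-zero, because $\xi(p)\ne0$ is orthogonal to the positive definite span of the $[\bar h_i]$, by Lemma 1.

For a non-zero class, anti-self-duality is a transverse condition on the metric, of codimension $b_+(M)=b_+(X)+k$ ([DK], Section 4.3). There are countably many possible classes $\xi$, and for each there are only $k+1$ parameters $(t,x)$. So an arbitrarily small change of the path of metrics, fixing its ends, removes all reducible solutions. This proves Theorem 9 for $b_+>1$. ∎

### 4.3 The case $b_+=1$

Now the family $(R_t)$ may cross walls, and the number of walls need not be bounded as $N\to\infty$. We add a term to the equation whose effect is to keep the period point equal to $\omega_0$.

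For each $t$, let $\omega$ be a self-dual harmonic form on $M$ with $\|\omega\|=1$ and $\int\omega\wedge\bar h_i=0$ for all $i$. The classes $\omega_0,[\bar h_1],\dots,[\bar h_k]$ span a maximal positive subspace of $H^2(M,\mathbb R)$. So there is a unique anti-self-dual harmonic form $\alpha$ such that $[\omega+\alpha]$ lies in this subspace. The coefficient of $\omega_0$ in $[\omega+\alpha]$ is non-zero, as one sees by pairing with $\omega$. When the necks shrink, $[\omega]\to\pm\omega_0$ and $\|\alpha\|\to0$.

For $\lambda\in[0,1]$, let $\mathcal P_\lambda$ be the span of the forms $\bar h_i$ and $\omega+\lambda\alpha$. There is a constant $\vartheta<1$, independent of $t$ and $r_1$, with
$$\|b^-\|\le\vartheta\|b^+\|\qquad\text{for all }b\in\mathcal P_\lambda .\tag{2}$$
For $\lambda=0,1$ this follows from positivity, compactness and the limits just mentioned. For the other values it follows by convexity, since for fixed coefficients $b^+$ is constant and $b^-$ is affine in $\lambda$.

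Let $\Delta_A$ be the Laplacian on sections of $su(E)$ over $M$. Let $\langle F_A,\alpha\rangle$ be the section of $su(E)$ obtained by pointwise contraction. For $\tau\ge1$ consider
$$F_A^+=\beta(A,s)^++\lambda\,{\rm Vol}(M)\;\omega\otimes e^{-\tau\Delta_A}\langle F_A,\alpha\rangle .\tag{$R_{t,\lambda}$}$$
The new term is gauge-equivariant and smoothing. The compactness argument of Proposition 7 therefore applies on $\{\varepsilon\le\delta/2\}$, uniformly in $\tau$.

**Lemma 11.** *After decreasing $\delta$ and $\kappa_0$, independently of $N$ and $r_1$, the following holds. Fix $E$ with $\kappa(E)<\kappa_0$, and fix $r_1$. If $\tau$ is sufficiently large, none of the equations $(R_{t,\lambda})$ has a solution with $\varepsilon=\delta/2$.*

**Proof:** Otherwise there is a convergent sequence of such solutions with $\tau_n\to\infty$. Let $(A,s)$ be the limit. After passing to a subsequence, the operators $\lambda_ne^{-\tau_n\Delta_{A_n}}$ converge in norm to a self-adjoint operator $T$. It satisfies $0\le T\le1$, and its image lies in $\ker\Delta_A$.

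Let $\mathfrak k\subset su(E)$ be the subbundle spanned by the parallel sections. Write $F=F'+F''$ according to the splitting $\mathfrak k\oplus\mathfrak k^\perp$. The new term takes values in $\mathfrak k$, and the relaxation respects the splitting. So the proof of (1) gives
$$\|F''^+\|\le\vartheta\|F''^-\|+C\varepsilon^2 .$$

Write $F'=\sum\varphi_a\otimes y_a$, where $(y_a)$ is a parallel orthonormal frame of $\mathfrak k$ with $Ty_a=\lambda_ay_a$. The forms $\varphi_a$ are closed, and
$$\varphi_a^+=\sum_ix_{ai}\bar h_i^++\lambda_a(\varphi_a,\alpha)\,\omega$$
with constants $x_{ai}$. This equation shows that $\varphi_a^+=b^+$ for some $b\in\mathcal P_{\lambda_a}$. It also shows that
$$\int_M\varphi_a\wedge(\omega+\lambda_a\alpha)=0 .$$

Each $iy_a$ is a real combination of parallel projections. Lemma 1 therefore gives $\int\varphi_a\wedge\bar h_i=0$. Hence $\int\varphi_a\wedge b=0$, that is,
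$$\|\varphi_a^+\|^2=(\varphi_a^-,b^-).$$
By (2), $\|\varphi_a^+\|\le\vartheta\|\varphi_a^-\|$.

Thus $F$ satisfies (1) with $\eta=0$ and with uniform constants. It follows that $\varepsilon^2\le C\kappa_0$. For small $\kappa_0$ this contradicts $\varepsilon=\delta/2$. ∎

Now we can finish the proof of Theorem 9.

**Proof:** Work on $\{\varepsilon<\delta/2\}$ with $\tau$ large. Raise $\lambda$ from $0$ to $1$ at the initial value of $t$. Then run through the family with $\lambda=1$. Finally lower $\lambda$ to $0$. By Lemma 11, the moduli space of this homotopy is compact.

Suppose that a solution has a parallel projection $p\neq0,1$. Multiplying $(R_{t,\lambda})$ by $p$, taking the trace and pairing with $\omega$, we obtain
$$\xi(p)\cdot[\omega+\lambda\alpha]=0 .$$
By Lemma 1, $\xi(p)$ is a non-zero class in $H^2(X,\mathbb Q)$, orthogonal to all $[\bar h_i]$. For $\lambda=1$ we conclude that $\xi(p)\cdot\omega_0=0$. This is impossible, since $\omega_0$ is generic.

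The values $\lambda<1$ occur only at neck size $r_1$. There $\xi(p)$ lies in a finite set independent of $r_1$, because $N\xi(p)$ is integral and $\|{\rm tr}(pF)\|\le\sqrt N\delta$. Since $[\omega+\lambda\alpha]\to\pm\omega_0$ as $r_1\to0$, this case is excluded by choosing $r_1$ small before choosing $\tau$.

So the homotopy has no reducible solutions, and Proposition 8 identifies its two ends. ∎

## 5 Manifolds with $e+\sigma=0$

For these manifolds $d(E)=4N\kappa(E)$. Theorem 9 therefore covers all degrees below $4\kappa_0N$.

**Corollary 12.** *Let $X,X'$ be as in Theorem 9, with $e+\sigma=0$. Their Donaldson invariants of degree zero agree up to sign in every rank. For every $d$, their invariants of degree $\le d$ agree up to sign in all ranks $N>d/4\kappa_0$.*

This applies to all smooth structures on the following manifolds and on their blow-ups: $S^1\times Y$ with $b_1(Y)>0$, surface bundles over $T^2$ with $b_+\geq 1$, and all manifolds with $b_+=1$ and $b_1=2$.

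**Example:** The invariants in question are non-zero in arbitrarily high degrees. Let $X$ be an abelian surface with $NS(X)=\mathbb ZH$, where $H$ is ample and $H^2=2n$. Let $E$ have rank $N>n$, with $c_1=H$ and $c_2=n$. Then $\kappa(E)=n/N$ and $d(E)=4n$.

The moduli space of stable sheaves with these invariants and fixed determinant is non-empty [Y]. All its points are locally free, by Bogomolov's inequality. It is smooth of the expected dimension, and $\mu_2(H)$ is a non-zero multiple of a Kähler class. Hence $D_X(E)(\mu_2(H)^{2n})\ne0$. By Corollary 12, every smooth structure on $T^4$ has this same non-zero invariant, up to sign, for all large $N$.

**Remark:** The hypothesis $e+\sigma=0$ cannot be omitted. For odd $N$, knot surgery on a K3 surface multiplies a non-zero invariant of degree zero by $\prod_{j=1}^{N-1}\Delta_K(e^{2\pi ij/N})$, whenever this product is non-zero [K]. So in that case the invariants of degree zero distinguish homeomorphic manifolds in arbitrarily large rank.

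We now turn to rank 2. Let $Y$ be a closed connected oriented 3-manifold. Fix a $U(2)$-bundle on $Y$ whose first Chern class is odd on some oriented surface. Let $I(Y)$ be the corresponding instanton Floer homology [D].

**Theorem 13.** *Let $W,W'$ be connected smooth cobordisms from $Y$ to itself with $e+\sigma=0$. Let $f:W\to W'$ be a homeomorphism which is the identity near the boundary. Let $E'$ be a bundle on $W'$ extending the given bundle on both ends. Then, for a suitable sign, the endomorphism*
$$I(W,f^*E')\mp I(W',E')$$
*of $I(Y)$ is nilpotent. In particular, every smooth cobordism homeomorphic to $[0,1]\times Y$ relative to the boundary induces an automorphism of $I(Y)$ which is unipotent up to sign.*

**Proof:** We use the Chern–Simons levels of the generators, in the spirit of filtered instanton homology [NST]. For a connection over a manifold with cylindrical ends, let $\kappa$ denote its Chern–Weil integral.

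Define a function $\ell$ on the generators of the Floer complex by
$$\ell(a)-\ell(b)=8\kappa(\zeta)-{\rm ind}(\zeta),$$
where $\zeta$ is any path from $a$ to $b$. Normalize it so that $\ell\equiv8\,CS$ modulo $\mathbb Z$.

The functional $CS$ takes only finitely many values modulo $\mathbb Z$ on flat connections. So there is a fixed set $\Lambda\subset\mathbb R$, a finite union of cosets of $\mathbb Z$, such that each $\ell(a)$ lies within $o(1)$ of a point $\bar\ell(a)\in\Lambda$. Here $o(1)$ denotes quantities which tend to zero with the size of the perturbations.

Close up a connection on $W$ from $a$ to $b$ by a path from $b$ to $a$. The index formula and the hypothesis $e+\sigma=0$ give
$$8\kappa={\rm ind}+\ell(a)-\ell(b).\tag{3}$$
The same formula holds on $W'$, on the cylinder, and for the relaxed equations on the common stabilization $M$.

Every perturbed instanton has $\kappa\ge-o(1)$. By (3) and the discreteness of $\Lambda$, either $\kappa=o(1)$, or $\kappa$ exceeds a fixed positive number. Call the solution *small* in the first case.

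Let $m,m'$ be the chain maps of $W,W'$. They do not increase $\bar\ell$. Their parts $m_0,m_0'$ which preserve $\bar\ell$ count the small solutions. Likewise the differential $\partial$ increases $\bar\ell$ by at most $1$. Its part $\partial_0$ which increases $\bar\ell$ by exactly $1$ counts the small trajectories.

Now use the family $(R_t)$ of Section 4.1 on $M$, with cylindrical ends attached and with small generic perturbations. We measure $\varepsilon$ on the compact part, and keep the condition $\varepsilon<\delta$. The ends contribute at least $-o(1)$ to $\kappa$. Proposition 7 *i)* therefore gives
$$\varepsilon^2\le C(\kappa+o(1)).$$
So all solutions have $\kappa\geq -o(1)$, and the small ones stay away from $\varepsilon=\delta$. Small solutions cannot bubble, and they can break only into small pieces. They are irreducible, because their limits are.

The gluing argument of Proposition 8 identifies the small solutions of index $0$ at the two ends of the family with those counted by $m_0$ and $m_0'$. Let $H$ count the small solutions of index $-1$ in the family. By (3), $H$ lowers $\bar\ell$ by exactly $1$. Counting the ends of the one-dimensional spaces of small solutions gives
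$$m_0\mp m_0'=\partial_0H+H\partial_0 .$$
Hence $m\mp m'-\partial H-H\partial$ strictly decreases $\bar\ell$. The complex is finitely generated, so this chain map is nilpotent, and so is the map it induces on $I(Y)$.

For the last assertion, take $W'$ to be the product cobordism. ∎

**Remark:** Suppose that $e=\sigma=0$, that $b_+>1$, and that the Seiberg–Witten basic classes are mutually orthogonal. The conjecture of [MM] predicts that the invariant of degree zero is, up to an elementary factor,
$$\prod_{j=1}^{N-1}\ \sum_{\mathfrak c}SW_X(\mathfrak c)\,e^{\pi ij\,c_1(\mathfrak c)\cdot w/N}.$$
For $w^2=0$ these numbers are essentially the cyclic resultants of a reciprocal polynomial. Such resultants determine the polynomial up to sign when none of its zeros is a root of unity [F]. By Corollary 12, the Donaldson side of this prediction is a homeomorphism invariant. The corresponding statement for the Seiberg–Witten invariants still requires a comparison of the two theories, which is not given here.
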